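\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue,urlcolor=red]{hyperref}

\DeclareMathOperator{\N}{N}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{A power saving for distinct distances from three points}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that three non-collinear points need not determine a near-linear number of distinct distances to a planar set. For any three points and every large $n$, we construct $n$ points whose distances to the three take at most $n^{1-1/800}$ values. A power saving persists for every finite set of given points, with no assumption on their coordinates. The rotations used in the construction come from a tower of number fields of bounded root discriminant.
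\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Elekes and Szab\'o \cite{ES12} proved that three families of $m$ concentric circles with non-collinear centers have $O(m^{2-\eta})$ triple points for some $\eta>0$. The problem goes back to Erd\H{o}s--Lov\'asz--Vesztergombi \cite{ELV89}, and it can be phrased in terms of distinct distances. For finite sets $Q,P\subset\mathbb R^2$, put
\[
D(Q,P)=\#\{\lvert p-x\rvert : p\in Q,\ x\in P\}.
\]
We call the points of $Q$ pins, and we write $n=\lvert P\rvert$.

Three collinear pins can have $D(Q,P)=O(\sqrt n)$, by a construction of Elekes \cite{Ele95}. For three non-collinear pins, the Elekes--Szab\'o theorem gives a lower bound with an exponent slightly above $1/2$. Sharir--Solymosi \cite{SS16} raised the exponent to $6/11$, and the Elekes--Szab\'o estimate of Solymosi--Zahl \cite{SZ24} raises it to $7/12$. In the other direction, a square grid and three of its points give $O(n/\sqrt{\log n})$. We know of no earlier example with a power saving, even for one non-collinear triple. The surveys \cite{She14,deZ18} give more background. This leaves the following question.

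\begin{ques}[Distinct distances from three points]\label{ques:pins}
Let $Q$ consist of three non-collinear points. Is it true that, for every $\epsilon>0$, there is a constant $C_{Q,\epsilon}>0$ with
\[
D(Q,P)\geq C_{Q,\epsilon}\lvert P\rvert^{1-\epsilon}
\]
for all finite $P\subset\mathbb R^2$?
\end{ques}

A bound of this strength holds for $D(P,P)$, by Guth--Katz \cite{GK15}. A positive answer would also follow from a near-linear bound in the Elekes--Szab\'o theorem. Makhul--Roche-Newton--Warren--de Zeeuw \cite{MRWZ20} showed that such a bound fails for a certain parabolic cylinder, but their surface does not arise from a non-collinear triple. We show that the answer to Question~\ref{ques:pins} is negative for every triple, and that adding finitely many pins does not change this.

\begin{thm}\label{thm:main}
For every integer $k\geq 2$ there is an integer $n_0(k)$ with the following property. If $Q\subset\mathbb R^2$ is any set of $k$ points and $n\geq n_0(k)$, then some set $P\subset\mathbb R^2$ of $n$ points satisfies
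\begin{equation}\label{eq:main-bound}
D(Q,P)\leq n^{1-\frac{1}{400(k-1)}}.
\end{equation}
\end{thm}

In the language of circles, the case $k=3$ reads as follows.

\begin{cor}\label{cor:circles}
For any three distinct centers and every sufficiently large $m$, one can draw $m$ circles about each center so that at least $m^{1+1/800}$ points lie on a circle of each family.
\end{cor}

The proof moves the pins instead of the points. Identify $\mathbb R^2$ with $\mathbb C$. If $\lvert u\rvert=1$, then
\begin{equation}\label{eq:identity}
\lvert \bar u(z-t)-p\rvert=\lvert z-(t+up)\rvert.
\end{equation}
Let $u$ run over a set $U$ of rotations and $t$ over a set $T$ of translations. For generic $z$, the points $\bar u(z-t)$ are all different, so there are $\lvert U\rvert\lvert T\rvert$ of them. By \eqref{eq:identity}, their distances to $p$ take at most $\lvert T+Up\rvert$ values. We therefore want $T+Up$ to be much smaller than $\lvert U\rvert\lvert T\rvert$ for every pin $p$.

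We take $U$ inside the unit polydisc $B$ of a fractional ideal in a CM field of degree $2d$, and we let $T$ be the sum of the sets $Bp$ over the pins. Then $\lvert T+Up\rvert\leq 25^d\lvert T\rvert$, whatever the pins are. Split primes make $\lvert U\rvert$ exponentially larger than $25^d$, while $\lvert B\rvert$ remains exponential in $d$.

The arithmetic part of the argument is not new. The use of towers to produce many elements of modulus one is due to OpenAI \cite{OAI26}; see also \cite{ABG+26}. We follow refinements of Sawin \cite{Saw26}, and we cut the tower by the method of Hajir--Maire--Ramakrishna \cite{HMR21}. We include proofs in order to fix the constants. The closest geometric construction is that of Solymosi \cite{Sol26}, who uses disjoint rotated copies of a translated set to combine many unit distances with a sum-product saving. Roche-Newton--Schildkraut--Warren \cite{RSW26} absorb integer shifts into a box of algebraic integers by factoring out a unit, which parallels \eqref{eq:identity}. Our contribution is the passage to pinned distances in Lemma~\ref{lem:pins}, where the pins may be transcendental and are unrelated to the number field.

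\section{Polydiscs in fractional ideals}\label{sec:polydiscs}

This section contains two packing estimates. The first is the complex form of the upper bound in \cite[Lemma~3.3]{BSSZ26}.

Let $K$ be a totally imaginary number field of degree $2d$. Choose one embedding $\sigma_1,\ldots,\sigma_d$ from each conjugate pair, and use these to regard $K$ as a subset of $\mathbb C^d$. For $x\in K$, put $\lVert x\rVert=\max_j\lvert\sigma_j(x)\rvert$. For a nonzero integral ideal $\mathfrak a$ of $K$, with absolute norm $\N\mathfrak a$, put
\[
B(\mathfrak a)=\{x\in\mathfrak a^{-1} : \lVert x\rVert\leq 1\}.
\]

\begin{lem}[Polydisc estimates]\label{lem:polydisc}
Let $B=B(\mathfrak a)$. Then
\begin{equation}\label{eq:size}
\lvert B\rvert\leq 9^d\N\mathfrak a,
\end{equation}
and there is a set $X\subset K$ such that
\begin{equation}\label{eq:cover}
B+B\subset X+B
\qquad\text{and}\qquad
\lvert X\rvert\leq 25^d.
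\end{equation}
\end{lem}

\begin{proof}
Suppose that a subset of the polydisc of radius $R$ in $\mathbb C^d$ has all its mutual sup-norm distances at least $\delta$. The open polydiscs of radius $\delta/2$ about its points are disjoint and lie in the polydisc of radius $R+\delta/2$. By volume, the subset has at most
\begin{equation}\label{eq:packing}
(1+2R/\delta)^{2d}
\end{equation}
points.

A nonzero $x\in\mathfrak a^{-1}$ satisfies
\[
\lVert x\rVert^{2d}\geq\lvert N_{K/\mathbb Q}(x)\rvert\geq(\N\mathfrak a)^{-1}.
\]
So \eqref{eq:packing} applies to $B$ with $R=1$ and $\delta=(\N\mathfrak a)^{-1/(2d)}\leq 1$. It gives $\lvert B\rvert\leq(3/\delta)^{2d}$, which is \eqref{eq:size}.

Let $X$ be a maximal subset of $B+B$ whose mutual distances all exceed $1$. Taking $R=2$ and $\delta=1$ in \eqref{eq:packing} gives $\lvert X\rvert\leq 25^d$. By maximality, for each $y\in B+B$ there is an $x\in X$ with $\lVert y-x\rVert\leq 1$. Since $y-x\in\mathfrak a^{-1}$, we have $y-x\in B$. This gives \eqref{eq:cover}.
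\end{proof}

\section{From rotations to pinned distances}\label{sec:pins}

The following lemma is the geometric step. It uses no number theory.

\begin{lem}\label{lem:pins}
Let $U,B,X\subset\mathbb C$ be finite nonempty sets such that $U\subset B$, every element of $U$ has modulus $1$, and $B+B\subset X+B$. Let $Q\subset\mathbb C$ have $k\geq 2$ points, and let $n\geq\lvert U\rvert\lvert B\rvert^{k-1}$ be an integer. Then some set $P\subset\mathbb C$ of $n$ points satisfies
\[
D(Q,P)\leq 2k\,\frac{\lvert X\rvert}{\lvert U\rvert}\,n.
\]
\end{lem}

\begin{proof}
Write $Q=\{p_1,\ldots,p_k\}$. After a translation, we may assume that $p_1=0$. Put
\[
T=\{b_2p_2+\cdots+b_kp_k : b_2,\ldots,b_k\in B\},
\]
so that $\lvert T\rvert\leq\lvert B\rvert^{k-1}$. We claim that
\begin{equation}\label{eq:absorb}
\lvert T+Up_j\rvert\leq\lvert X\rvert\lvert T\rvert
\qquad(1\leq j\leq k).
\end{equation}
For $j=1$ this is clear. Let $j\geq 2$, let $t=b_2p_2+\cdots+b_kp_k\in T$, and let $u\in U$. Since $b_j+u\in B+B$, we can write $b_j+u=x+b_j'$ with $x\in X$ and $b_j'\in B$. Then $t+up_j\in xp_j+T$. Hence $T+Up_j\subset Xp_j+T$, and \eqref{eq:absorb} follows. No independence of the pins has been used.

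Put
\[
m=\left\lceil\frac{n}{\lvert U\rvert\lvert T\rvert}\right\rceil.
\]
The hypothesis on $n$ gives $n\geq\lvert U\rvert\lvert T\rvert$, so $m\leq 2n/(\lvert U\rvert\lvert T\rvert)$. For $z_1,\ldots,z_m\in\mathbb C$, consider the points
\begin{equation}\label{eq:points}
\bar u(z_\ell-t)
\qquad(1\leq\ell\leq m,\ u\in U,\ t\in T).
\end{equation}
Two different triples $(\ell,u,t)$ and $(\ell',u',t')$ give the same point exactly when
\[
\bar uz_\ell-\bar u'z_{\ell'}=\bar ut-\bar u't'.
\]
If $(\ell,u)=(\ell',u')$, then $t\neq t'$ and this equation has no solution. Otherwise its left side is a nonzero linear form in $(z_1,\ldots,z_m)$, so it defines an affine hyperplane in $\mathbb C^m$. Choose $(z_1,\ldots,z_m)$ outside these finitely many hyperplanes. Then \eqref{eq:points} lists $m\lvert U\rvert\lvert T\rvert\geq n$ different points. Let $P$ consist of any $n$ of them.

By \eqref{eq:identity}, the distance from $p_j$ to a point of $P$ has the form $\lvert z_\ell-y\rvert$ with $1\leq\ell\leq m$ and $y\in T+Up_j$. Summing \eqref{eq:absorb} over the pins, we obtain
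\[
D(Q,P)\leq km\lvert X\rvert\lvert T\rvert\leq 2k\,\frac{\lvert X\rvert}{\lvert U\rvert}\,n.
\qedhere
\]
\end{proof}

\section{Elements of modulus one}\label{sec:modulus-one}

We now produce the rotations. The argument is the class-group pigeonhole of \cite{OAI26,ABG+26}, with relative norms matched as in \cite{Saw26}.

\begin{lem}\label{lem:modulus-one}
Let $F$ be a totally real number field of degree $d$, let $K=F(i)$, and let $h_K$ be the class number of $K$. Let $\mathfrak p_1,\ldots,\mathfrak p_s$ be distinct primes of $F$ which split in $K$, and let $w$ be a positive integer. Then $K$ has an integral ideal $\mathfrak a$ with
\[
\N\mathfrak a=\prod_{j=1}^s(\N\mathfrak p_j)^w
\]
such that $B(\mathfrak a)$ contains at least
\[
\frac{(w+1)^s}{2^dh_K}
\]
elements which have modulus $1$ in every complex embedding of $K$.
\end{lem}

\begin{proof}
Let a bar denote the nontrivial automorphism of $K/F$. Since $F$ is totally real, every embedding of $K$ carries it to complex conjugation. Write $\mathfrak p_j\mathcal O_K=\mathfrak P_j\overline{\mathfrak P}_j$. For $\nu\in\{0,\ldots,w\}^s$, put
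\[
\mathfrak a_\nu=\prod_{j=1}^s\mathfrak P_j^{\nu_j}\,\overline{\mathfrak P}_j^{\,w-\nu_j}.
\]
These $(w+1)^s$ ideals are distinct. Each has the norm stated in the lemma, and $\mathfrak a_\nu\overline{\mathfrak a}_\nu$ does not depend on $\nu$.

At least $(w+1)^s/h_K$ of them lie in one ideal class. Fix one ideal $\mathfrak b$ among these, and write each of them as $\mathfrak a_\nu=\gamma_\nu\mathfrak b$ with $\gamma_\nu\in K^\times$. Since $\mathfrak a_\nu\overline{\mathfrak a}_\nu=\mathfrak b\overline{\mathfrak b}$, the element $\gamma_\nu\bar\gamma_\nu$ of $F$ is a unit. By Dirichlet's unit theorem, $\mathcal O_F^\times$ has $2^d$ classes modulo squares. Hence there is a set $I$ of at least $(w+1)^s/(2^dh_K)$ indices on which the square class of $\gamma_\nu\bar\gamma_\nu$ is constant.

Fix $\mu\in I$, and put $\mathfrak a=\mathfrak a_\mu$. For $\nu\in I$, choose $\varepsilon_\nu\in\mathcal O_F^\times$ with $\gamma_\nu\bar\gamma_\nu=\varepsilon_\nu^2\gamma_\mu\bar\gamma_\mu$, and put
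\[
u_\nu=\frac{\gamma_\nu}{\varepsilon_\nu\gamma_\mu}.
\]
Then $u_\nu\bar u_\nu=1$, so $u_\nu$ has modulus $1$ in every embedding. Also
\[
u_\nu\mathcal O_K=\mathfrak a_\nu\mathfrak a^{-1}\subset\mathfrak a^{-1}.
\]
Thus the elements $u_\nu$ lie in $B(\mathfrak a)$. They are distinct because they generate distinct fractional ideals.
\end{proof}

\section{A tower with small residue degrees}\label{sec:tower}

In this section, we construct the fields and bound their class numbers. For a pro-$2$ group $G$, let $g(G)$ and $r(G)$ be its generator rank and relation rank. We quote two standard theorems.

\begin{enumerate}
\item[(T1)] (Golod--Shafarevich; see \cite[Theorem~3.9.7]{NSW08}.) If $G$ is a nontrivial finite $2$-group, then $r(G)>g(G)^2/4$.
\item[(T2)] (Shafarevich; see \cite[Theorem~10.7.7]{NSW08} or \cite[Chapter~11]{Koc02}.) Let $\Sigma$ be a finite nonempty set of odd primes. Let $G$ be the Galois group of the maximal totally real pro-$2$ extension of $\mathbb Q$ unramified outside $\Sigma$. Then $r(G)\leq g(G)$.
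\end{enumerate}

Let $\Sigma$ be the set of the $20$ odd primes up to $73$, and let $R$ be their product. Then
\begin{equation}\label{eq:R}
R<2.1\cdot 10^{28}.
\end{equation}
Let $S$ be the following set of $50$ primes, all congruent to $1$ modulo $4$:
\[
\begin{array}{rrrrrrrrrr}
89&97&101&109&113&137&149&157&173&181\\
193&197&229&233&241&257&269&277&281&293\\
313&317&337&349&353&373&389&397&401&409\\
421&433&449&457&461&509&521&541&557&569\\
577&593&601&613&617&641&653&661&673&677
\end{array}
\]
We write $\Delta_L$ for the absolute value of the discriminant of a number field $L$.

\begin{prop}\label{prop:tower}
For every sufficiently large power of two $d$, there is a totally real Galois number field $F$ of degree $d$ with the following properties.
\begin{enumerate}
\item[(P1)] Every $p\in S$ is unramified in $F$ and has residue degree at most $2$.
\item[(P2)] The discriminant satisfies $\Delta_F\leq R^{d/2}$.
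\item[(P3)] The class number of $K=F(i)$ satisfies $h_K\leq e^{40d}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G$ be the group in (T2). The real quadratic fields unramified outside $\Sigma$ are the fields $\mathbb Q(\sqrt a)$ with $a>1$, $a\mid R$, and $a\equiv 1\pmod 4$. Since $3\in\Sigma$, there are $2^{19}-1$ of them. Thus $g(G)=19$, and (T2) gives $r(G)\leq 19$.

For each $q\in\Sigma$, choose an inertia subgroup of $G$ at $q$. It is tame, hence procyclic; let $\tau_q$ be a generator. For each $p\in S$, choose a Frobenius element $\varphi_p\in G$. Let $H$ be the quotient of $G$ by the closed normal subgroup generated by the $70$ elements $\tau_q^2$ and $\varphi_p^2$. Squares lie in the Frattini subgroup, so $g(H)=19$ and
\[
r(H)\leq 19+70=89<\frac{19^2}{4}.
\]
By (T1), the group $H$ is infinite. A finite $2$-group has quotients of every order dividing its own. Hence $H$ has a finite quotient of order $d$ for every power of two $d$. Let $F$ be the corresponding field.

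The relations $\varphi_p^2=1$ give (P1). The relations $\tau_q^2=1$ show that each $q\in\Sigma$ has ramification index $e_q\leq 2$ in $F$. The ramification is tame, so the exponent of $q$ in $\Delta_F$ is $d(1-1/e_q)\leq d/2$. No other prime ramifies, and (P2) follows.

The relative discriminant of $K/F$ divides $4\mathcal O_F$. By (P2) and \eqref{eq:R},
\[
\sqrt{\Delta_K}\leq 2^d\Delta_F\leq(2\sqrt R)^d\leq(3\cdot 10^{14})^d.
\]
By Minkowski's theorem, every ideal class of $K$ contains an integral ideal of norm at most
\[
Y=\left(\frac4\pi\right)^d\frac{(2d)!}{(2d)^{2d}}\sqrt{\Delta_K}.
\]
Since $4/(\pi e^2)<0.18$, Stirling's formula gives
\[
Y\leq(5.4\cdot 10^{13})^d\leq e^{31.7d}
\]
for all large $d$. Comparing Euler products gives $\zeta_K(1.1)\leq\zeta(1.1)^{2d}\leq 11^{2d}\leq e^{4.8d}$. Therefore
\[
h_K\leq\sum_{\N\mathfrak b\leq Y}1\leq Y^{1.1}\zeta_K(1.1)\leq e^{(34.87+4.8)d}\leq e^{40d},
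\]
where the sum runs over nonzero integral ideals of $K$. This is (P3).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof-main}

We apply Lemmas~\ref{lem:polydisc} and~\ref{lem:modulus-one} to the fields of Proposition~\ref{prop:tower}, and pass the resulting sets to Lemma~\ref{lem:pins}. All logarithms are natural.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be the power of two for which
\begin{equation}\label{eq:d-choice}
4300(k-1)d\leq\log n<8600(k-1)d.
\end{equation}
If $n$ is large in terms of $k$, then $d$ is large enough for Proposition~\ref{prop:tower}. Let $F$ and $K=F(i)$ be the fields it provides.

By (P1), each $p\in S$ lies below at least $d/2$ primes of $F$, and each of these has norm at most $p^2$. They all split in $K$, because $p\equiv 1\pmod 4$ implies that $-1$ is a square in $\mathbb Q_p$. Choose exactly $d/2$ primes above each $p\in S$. This gives $s=25d$ primes, each of norm at most $677^2$.

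Apply Lemma~\ref{lem:modulus-one} to these primes with $w=13$. We obtain an ideal $\mathfrak a$ with
\[
\N\mathfrak a\leq 677^{650d}.
\]
Put $B=B(\mathfrak a)$. Since $\log 677<6.518$ and $\log 9<2.2$, the estimate \eqref{eq:size} gives
\begin{equation}\label{eq:B-upper}
\lvert B\rvert\leq e^{4240d}.
\end{equation}
By (P3), the number of elements of $B$ which have modulus $1$ in every embedding is at least
\[
\frac{14^{25d}}{2^de^{40d}}\geq e^{(65.9-0.7-40)d}\geq e^{25d}.
\]
Choose a set $U$ of such elements with
\begin{equation}\label{eq:U-size}
e^{25d}\leq\lvert U\rvert\leq e^{26d}.
\end{equation}
Let $X$ be as in \eqref{eq:cover}. Fix one embedding of $K$, and use it to regard $U$, $B$ and $X$ as subsets of $\mathbb C$. This preserves their cardinalities and the inclusion $B+B\subset X+B$.

By \eqref{eq:d-choice}, \eqref{eq:B-upper} and \eqref{eq:U-size},
\[
\lvert U\rvert\lvert B\rvert^{k-1}\leq e^{26d+4240(k-1)d}\leq e^{4300(k-1)d}\leq n.
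\]
So Lemma~\ref{lem:pins} applies, and it gives a set $P$ of $n$ points with
\[
D(Q,P)\leq 2k\,\frac{25^d}{e^{25d}}\,n\leq 2k\,e^{-21.7d}\,n.
\]
The upper bound in \eqref{eq:d-choice} now yields
\[
D(Q,P)\leq 2k\,n^{1-\frac{21.7}{8600(k-1)}}.
\]
Since $21.7/8600>1/400$, this implies \eqref{eq:main-bound} once $n$ is large in terms of $k$. None of the thresholds depends on the positions of the pins.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circles}]
Let $Q$ be the set of centers, and let $P$ be given by Theorem~\ref{thm:main} with $n=\lceil m^{1+1/800}\rceil$. Since $(1+1/800)(1-1/800)<1$, we have $D(Q,P)\leq m$ for large $m$. We may assume that $P\cap Q=\emptyset$, since this only removes finitely many more hyperplanes from the choice of $(z_\ell)$ in Lemma~\ref{lem:pins}. Choose $m$ positive radii which include all distances between $Q$ and $P$, and draw the circles of these radii about each center. Every point of $P$ lies on a circle of each family.
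\end{proof}

\begin{rem}\label{rem:exponent}
Theorem~\ref{thm:main} answers Question~\ref{ques:pins}, but it does not determine the true exponent. For three non-collinear pins, the minimum of $D(Q,P)$ over sets of $n$ points now lies between a constant multiple of $n^{7/12}$ and $n^{799/800}$. We chose the numerical parameters to be easy to check, and did not optimize them. We also do not know whether the saving must tend to zero as the number of pins grows.
\end{rem}

\end{document}
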